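\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{hp}[thm]{Hypotheses}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PO}{\mathcal{P}(\Omega)}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\dw}{\mathbf{d}_1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\rn}[1]{[\![#1]\!]}

\begin{document}

\title[The Master Equation with State Constraints]{The Master Equation in a Bounded Domain with State Constraints and Common Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

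\begin{abstract}
We consider monotone Mean Field Games in which the players must keep their state inside a bounded domain by means of their own control. The value is then infinite at the boundary and the optimal drift is singular. We prove that the second order Master Equation has a unique classical solution, for any time horizon and any intensity of the common noise. The result covers the quadratic Hamiltonian in smooth or convex domains, and subquadratic Hamiltonians in smooth domains. We also solve the state-constrained Nash system for large $N$ and show that it converges to the Master Equation with rate $1/N$, uniformly up to the boundary.
\end{abstract}

\maketitle

\section{Introduction}

Mean Field Games were introduced by Lasry and Lions \cite{LL} and by Huang, Malham\'e and Caines \cite{HMC} to describe equilibria in a large population of identical agents. In the model considered here, an agent controls the process
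\begin{equation}\label{dyn}
dX_s=\alpha_s\,ds+dB_s+\sigma\,dW_s\,,
\end{equation}
where $B$ is a private Brownian motion and $W$ is a Brownian motion common to all. The agent pays
\[
\E\Big[\int_t^T\big(L(\alpha_s)+F(X_s,m_s)\big)ds+G_0(X_T,m_T)\Big]\,,
\]
where $m_s$ is the law of the population given $W$. Lions showed that the equilibrium value $U(t,x,m)$, seen as a function of the initial law $m$, should solve a single equation, the \emph{Master Equation}.

In many models the state has to stay in a domain $\Omega$, see for instance \cite{ABLLM}. One can obtain this by reflecting the agents, by removing them when they exit, or by choosing a dynamics which leaves $\Omega$ invariant. A \emph{state constraint} is different: nothing protects the agents at the boundary, and a control is admissible only if it keeps $X$ in $\Omega$. For a single agent this problem was solved by Lasry and Lions \cite{LL89}. If the Hamiltonian $H(p)=\sup_\alpha(-\alpha\cdot p-L(\alpha))$ grows like $|p|^q$, with $1<q\le2$, the value blows up at $\partial\Omega$ and the optimal drift behaves like the inverse of the distance from $\partial\Omega$.

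Setting $\nu=(1+\sigma^2)/2$, the Master Equation with state constraints reads
\begin{equation}\label{Master}
\left\{
\begin{aligned}
&-\partial_tU-\nu\Delta_xU+H(D_xU)-\int_\Omega\big(\nu\,\dv_yD_mU+\sigma^2\dv_xD_mU\big)\,dm(y)\\
&\quad+\int_\Omega D_mU\cdot H_p(D_xU(t,y,m))\,dm(y)-\frac{\sigma^2}2\iint_{\Omega^2}\tr\, D^2_{mm}U\,dm\,dm=F(x,m)\,,\\
&U(T,x,m)=G_0(x,m)\,,\\
&U(t,x,m)\to+\infty\quad\text{as }x\to\partial\Omega\,,\ t<T\,.
\end{aligned}
\right.
\end{equation}
In contrast with the reflected case, no boundary condition is prescribed in the variable $y$.

The main use of the Master Equation is the \emph{convergence problem}. For $\boldsymbol x\in\Omega^N$ let $m^i_{\boldsymbol x}=\frac1{N-1}\sum_{j\ne i}\delta_{x_j}$. The closed-loop equilibria of the $N$-player game are described by the Nash system
\begin{equation}\label{Nash}
\left\{
\begin{aligned}
&-\partial_tv^i-\frac12\sum_j\Delta_jv^i-\frac{\sigma^2}2\sum_{j,l}\tr\, D_jD_lv^i+H(D_iv^i)\\
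&\hspace{3cm}+\sum_{j\ne i}H_p(D_jv^j)\cdot D_jv^i=F(x_i,m^i_{\boldsymbol x})\,,\\
&v^i(T,\boldsymbol x)=G_0(x_i,m^i_{\boldsymbol x})\,,\qquad v^i\to+\infty\ \text{ as }x_i\to\partial\Omega\,,\ t<T\,,
\end{aligned}
\right.
\end{equation}
and one wants to show that $v^i$ is close to $U(t,x_i,m^i_{\boldsymbol x})$.

Without boundary, this program was carried out by Cardaliaguet, Delarue, Lasry and Lions \cite{CDLL}; see also \cite{CCD,CD,MZ}, and \cite{JM} for a recent approach through the Nash system. In bounded domains, Ricciardi treated reflection \cite{Ric,Ric2}, Di Persio, Garbelli and Ricciardi treated absorption \cite{DGR}, and Zitridis treated invariance conditions \cite{Zit}. These works concern the equation without common noise, and their optimal drifts are bounded. Under state constraints, the results we know concern the Mean Field Games system: \cite{CC,CCC} in the deterministic case, and \cite{PR,GR} for ergodic problems with diffusion. To our knowledge, neither \eqref{Master} nor \eqref{Nash} has been solved before, even for $\sigma=0$.

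We prove that \eqref{Master} has a unique classical solution for all $T$ and $\sigma$, and that
\[
\sup_{t,\boldsymbol x}\,\big|v^i(t,\boldsymbol x)-U(t,x_i,m^i_{\boldsymbol x})\big|\le \frac CN\,,
\]
although both functions are infinite at the boundary. For $q=2$ the domain can be any bounded open convex set, or any smooth domain, and the data satisfy no compatibility condition at $\partial\Omega$. For $q<2$ the domain is smooth, and the terminal cost must contain the boundary profile of \cite{LL89}. We do not treat $q>2$, nor variable diffusion coefficients.

The method of \cite{CDLL} removes the common noise by a random translation. Here this would produce a domain moving along a Brownian path, in which global Schauder estimates are not available. We avoid boundary regularity theory altogether. After subtracting a fixed singular profile $u_0$, we prove three separate estimates for $U-u_0$:
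\begin{itemize}
\item a global Lipschitz estimate, by coupling through the private noise only;
\item smoothness in $m$ with respect to the total variation norm;
\item scale invariant interior estimates, obtained for each path of $W$ until the boundary has moved too close.
\end{itemize}
Interpolation then gives all the derivatives in \eqref{Master}. Their bounds are singular at $\partial\Omega$, but the constraint repels the agents strongly enough to make these singularities integrable along the trajectories.

Several ingredients are borrowed. The subtraction of a singular profile follows Leonori and Porretta \cite{LP}. The Girsanov description of the population is that of Carmona and Lacker \cite{CL}, and the coupling by change of measure is that of \cite{ATW}. Continuing a short time solution by means of a Lipschitz bound due to monotonicity is the strategy of \cite{CCD,CD,BLL}. The comparison with the Nash system is adapted from \cite{CDLL}.

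Section 2 contains the assumptions and the statements. Section 3 studies the profile and the associated diffusion. In Section 4 we construct $U$ and prove its Lipschitz continuity, and in Section 5 we estimate its derivatives. In Section 6 we show that $U$ solves \eqref{Master}. Convergence and uniqueness are proved in Section 7.

\section{Notation, Assumptions and Main Results}

We fix $T>0$, $\sigma\ge0$ and a bounded connected open set $\Omega\subset\R^n$. We call $d(x)$ the distance of $x$ from $\partial\Omega$. If $\partial\Omega$ is smooth, $\varrho\in\mathcal C^\infty(\overline\Omega)$ is positive in $\Omega$ and equal to $d$ near $\partial\Omega$.

$\Lip$ is the space of Lipschitz functions on $\Omega$, normed by the sum of the supremum and the Lipschitz constant. For $s\ge0$ and $j\in\mathbb N$ we use the interior norms
\[
\norm{\phi}_{s,j}=\sup_{y\in\Omega}\ d(y)^j\norm{\phi(y+d(y)\,\cdot\,)}_{\mathcal C^s(B_{1/4})}\,,
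\]
where the $\mathcal C^0$ norm is the supremum norm. We call $\mathcal C^s_*$ the space defined by $\norm{\cdot}_{s,0}$.

The set $\PO$ of probability measures carries the Wasserstein distance $\dw$. For a signed measure, $\norm\mu$ is the total variation norm. If $\X$ is $\Lip$ or $\mathcal C^s_*$, we set $\norm\mu_{\X'}=\sup\{\int\phi\,d\mu:\norm\phi_\X\le1\}$, so that $\norm\mu_{\X'}\le\norm\mu$.

As in \cite{CDLL,Ric}, the flat derivative of $U$ is a function such that
\[
U(m')-U(m)=\int_0^1\!\!\int_\Omega\frac{\delta U}{\delta m}(m+\theta(m'-m),y)\,(m'-m)(dy)\,d\theta\,,
\]
and $D_mU=D_y\frac{\delta U}{\delta m}$, $D^2_{mm}U=D_yD_{y'}\frac{\delta^2U}{\delta m^2}$.

We also need a notion which involves no regularity in $y$. A bounded map $\Phi$ from $\PO$ to a Banach space is \emph{smooth} if it has derivatives $\Phi',\Phi'',\dots$ of all orders along segments. These are required to be multilinear maps on the measures of mass zero, bounded for the total variation norm uniformly in $m$. We use the same word on bounded convex subsets of Banach spaces. The chain rule holds, and the fixed point of a smooth uniform contraction depends smoothly on the parameter: the usual proofs only involve segments.

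\begin{hp}\label{hyp}
We assume the following.
\begin{itemize}
\item[(i)] One of these two cases holds:
\begin{itemize}
\item[(Q)] $H(p)=\frac12|p|^2$, and $\Omega$ is convex or has a $\mathcal C^\infty$ boundary. We set $q=2$.
\item[(S)] $\Omega$ has a $\mathcal C^\infty$ boundary, $H$ is $\mathcal C^\infty$ and convex, and $H(p)=|p|^q/q$ for large $|p|$, with $1<q<2$.
\end{itemize}
\item[(ii)] $G_0(x,m)=u_0(T,x)+G(x,m)$, with $u_0$ defined below.
\item[(iii)] $F$ and $G$ have flat derivatives of all orders. These functions, including $F$ and $G$, are continuous and have bounded derivatives of all orders in the space variables.
\item[(iv)] For all $m,m'\in\PO$,
\[
\int_\Omega(F(x,m)-F(x,m'))\,(m-m')(dx)\ge0\,,
\]
and the same holds for $G$.
\end{itemize}
\end{hp}

The \emph{profile} $u_0$ is defined as follows. In case (Q), let $\psi(s,x)$ be the bounded solution of $\partial_s\psi=\nu\Delta\psi$ with $\psi(0,\cdot)=1$ and $\psi=0$ on $\partial\Omega$, and set
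\[
u_0(t,x)=-2\nu\log\psi(T-t,x)\,.
\]
Then $u_0(T,\cdot)=0$, so that $G_0=G$.

In case (S) we use the following result of \cite{LL89}. There are $\lambda\in\R$ and $w\in\mathcal C^2(\Omega)$ such that
\[
-\nu\Delta w+\tfrac1q|Dw|^q=\lambda\,,\qquad w\to+\infty\text{ at }\partial\Omega\,,\qquad|Dw|\le Cd^{-1/(q-1)}\,.
\]
We will see that $w$ is smooth near $\partial\Omega$. We take for $u_0$ any smooth nonnegative function of $x$ which equals $w$ near $\partial\Omega$.

Hypotheses (iii) and (iv) hold, for example, for $F=K*m$ with $K$ smooth, even and positive definite. Such couplings do not satisfy in general the compatibility conditions required in \cite{Ric}.

A control $\alpha$ is \emph{admissible} if the solution of \eqref{dyn} stays in $\Omega$ on $[t,T]$ and $\E[\int_t^TL(\alpha)ds+u_0(T,X_T)]<\infty$. An \emph{equilibrium} from $(t,m)$ consists of a $W$-adapted flow $(m_s)$ and a control which is optimal against it from $m$-almost every starting point, such that $m_s$ is the law of $X_s$ given $W$ when $X_t$ has law $m$.

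\begin{defn}\label{classical}
$U=u_0+V$ is a \emph{classical solution} of \eqref{Master} if the following conditions hold.
\begin{itemize}
\item[(a)] $V$, its first two flat derivatives and the derivatives in \eqref{bounds} are jointly continuous for $t\in[0,T]$, $x,y,y'\in\Omega$ and $m\in\PO$, with
\begin{equation}\label{bounds}
\begin{gathered}
|V|+|D_xV|+|D_mV|+|D_xD_mV|\le C\,,\qquad|D^2_xV|\le Cd(x)^{-3/2}\,,\\
|D_yD_mV|\le Cd(y)^{-3/2}\,,\qquad|D^2_{mm}V|\le C\big(d(y)^{-3/2}+d(y')^{-3/2}\big)\,.
\end{gathered}
\end{equation}
\item[(b)] $V(T)=G$. If $\int d^{-3/2}dm<\infty$, then $V(\cdot,x,m)$ is of class $\mathcal C^1$ and the equation holds at $(t,x,m)$.
\end{itemize}
\end{defn}

The boundary condition in \eqref{Master} follows from (a). The integrability condition in (b) holds for all empirical measures and, by Lemma \ref{kato}, at almost every time along the equilibrium flows.

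\begin{thm}\label{main1}
Under Hypotheses \ref{hyp}, the Master Equation \eqref{Master} has a unique classical solution $U$. From every $(t,m)$ there is a unique equilibrium. Its feedback is $-H_p(D_xU(s,x,m_s))$ and its value is $U(t,\cdot,m)$.
\end{thm}

\begin{thm}\label{main2}
Under Hypotheses \ref{hyp}, there are $N_0$ and $C$ with the following property. For $N\ge N_0$, system \eqref{Nash} has a unique classical solution such that each $v^i-u_0(t,x_i)$ is bounded with bounded gradient. The feedbacks $\alpha^i=-H_p(D_iv^i)$ form a Nash equilibrium of the constrained game, and
\[
\big|v^i(t,\boldsymbol x)-U(t,x_i,m^i_{\boldsymbol x})\big|\le\frac CN\qquad\text{on }[0,T]\times\Omega^N\,.
\]
Moreover, along the equilibrium trajectory $\boldsymbol X$ issued from any $(t,\boldsymbol x)$,
\[
\E\int_t^T\big|\alpha^i(s,\boldsymbol X_s)+H_p\big(D_xU(s,X^i_s,m^i_{\boldsymbol X_s})\big)\big|^2ds\le\frac C{N^2}\,.
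\]
\end{thm}

\section{Preliminary estimates}

We set
\begin{gather*}
b=-H_p(Du_0)\,,\qquad f_0=-\partial_tu_0-\nu\Delta u_0+H(Du_0)\,,\\
h(x,z)=H(Du_0+z)-H(Du_0)+b\cdot z\,,\qquad\ell(x,\eta)=\sup_z\,(-\eta\cdot z-h(x,z))\,.
\end{gather*}
In case (Q) we have $f_0=0$ and $h=\frac12|z|^2$. In case (S), $f_0$ is constant near $\partial\Omega$. In both cases $f_0$, $h$ and $\ell$ do not depend on time. Since $0\le H_{pp}\le C$,
\begin{equation}\label{gap}
\mathcal R(x,\eta,z):=\ell(x,\eta)+\eta\cdot z+h(x,z)\ge c\,|\eta+h_z(x,z)|^2\,,
\end{equation}
and $\mathcal R$ vanishes for $\eta=-h_z(x,z)$. In particular $\ell(x,\eta)\ge c|\eta|^2$.

\begin{lem}\label{profile}
For all $j$ we have $|D^jb|\le C_jd^{-1-j}$. There is $\gamma\in[\frac32,2)$ such that, with $k(t,x)=C(d(x)^{-\gamma}+(T-t)^{-1/2})$,
\begin{equation}\label{twopoint}
(b(t,x)-b(t,x'))\cdot(x-x')\le\big(k(t,x)+k(t,x')\big)|x-x'|^2\qquad\forall x,x'\in\Omega\,.
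\end{equation}
Finally $0\le h\le C|z|^q$, and $|D_x^jD_z^lh|\le C_{j,l,R}\,d^{-j}$ for $|z|\le R$.
\end{lem}

\begin{proof}
We first note a consequence of semiconcavity. Suppose that $\phi>0$ satisfies
\begin{equation}\label{semi}
\phi(x')\le\phi(x)+D\phi(x)\cdot(x'-x)+M|x-x'|^2\qquad\forall x,x'\in\Omega\,.
\end{equation}
Divide by $\phi(x)$, add the symmetric inequality and use $r+r^{-1}\ge2$. This shows that $D\log\phi$ satisfies \eqref{twopoint} with $k=M/\phi$.

\emph{Case (Q).} Here $b=2\nu D\log\psi$. Fix $x$ and write $d=d(x)$. Let $s\ge d^2$. The Harnack inequality, together with the fact that $\psi$ decreases in $s$, gives $\psi\le C\psi(s,x)$ on $[s-d^2/2,s]\times B(x,d/2)$. If instead $s\le d^2$, then $\psi(s,x)\ge c$, and $\psi$ extends by $1$ as a solution for negative times. In both cases interior estimates give $|D^j\psi|\le C_jd^{-j}\psi$, hence the bounds on $D^jb$.

If $\Omega$ is convex, $\psi(s,\cdot)$ is log-concave \cite{BL}, and the left-hand side of \eqref{twopoint} is nonpositive.

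If $\Omega$ is smooth, write $\psi=\psi_0+e$ with $\psi_0=\mathrm{erf}(\varrho/\sqrt{4\nu s})$. The function $e$ has zero initial and boundary data. It solves the heat equation with a source which is $O(s^{-1/2})$, and smooth at the parabolic scale $\sqrt s$. Hence $|e|\le C\sqrt s$, and Schauder estimates at that scale give $|De|\le C$ and $|D^2e|\le Cs^{-1/2}$. Since $\mathrm{erf}$ is increasing and concave on $[0,\infty)$, $\psi$ satisfies \eqref{semi} with $M=Cs^{-1/2}$. The bounds on $e$ for small $s$, and Hopf's lemma for the remaining $s$, give $\psi\ge c\min(1,d/\sqrt s)$. So $M/\psi\le C(d^{-1}+s^{-1/2})$, and we can take $\gamma=3/2$.

\emph{Case (S).} Let $\beta=\frac{2-q}{q-1}$, $q'=\frac q{q-1}$ and $\theta=\frac12\min(1,\beta)$, and define $c_0$ by $(c_0\beta)^{q-1}=\nu q'$. For $r=d\mp\eps$, the functions $z^\pm=c_0r^{-\beta}\pm r^{\theta-\beta}$ satisfy
\[
-\nu\Delta z^\pm+\tfrac1q|Dz^\pm|^q-\lambda=\pm\nu(\beta-\theta)(1+\theta)\,r^{\theta-\beta-2}(1+o(1))\qquad\text{as }r\to0\,.
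\]
We compare $w$ with $z^\pm\pm C$ in a thin boundary layer and let $\eps\to0$. This gives $|w-c_0d^{-\beta}|\le Cd^{\theta-\beta}$.

The rescaled functions $d(y)^\beta w(y+d(y)\cdot)$ are therefore bounded in $\mathcal C^2(B_{1/2})$, by the gradient bound and interior estimates. They are within $O(d(y)^\theta)$ of smooth functions with nonvanishing gradient. So their gradient stays away from zero for small $d(y)$, and they are bounded in every $\mathcal C^j(B_{1/4})$. Interpolation gives $|D^j(w-c_0d^{-\beta})|\le C_jd^{\theta/2-\beta-j}$ near $\partial\Omega$. Consequently
\begin{equation}\label{bS}
b=\nu q'D\log\varrho+b_1\,,\qquad|D^jb_1|\le C_jd^{\theta/2-1-j}\,.
\end{equation}
The function $\varrho$ satisfies \eqref{semi}. With $\gamma=2-\theta/2$ we have
\[
|b_1(x)-b_1(x')|\le C\big(d(x)^{-\gamma}+d(x')^{-\gamma}\big)|x-x'|\,,
\]
as one sees by distinguishing whether $|x-x'|\le\frac12\min(d(x),d(x'))$ or not. This proves \eqref{twopoint}.

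Since $H_p$ is globally $(q-1)$-H\"older, $h\le C|z|^q$. Near $\partial\Omega$ we have $|Dw|\to\infty$ and $|D^jDw|\le Cd^{-j}|Dw|$. Hence $|D_x^jD_z^lh|\le Cd^{-j}|Dw|^{q-l}\le Cd^{-j}$ for $l\ge2$ and bounded $z$. The cases $l\le1$ follow because $h$ and $h_z$ vanish at $z=0$.
\end{proof}

We write the controls as $\alpha=b+\eta$, that is
\begin{equation}\label{sde}
dX_s=(b(s,X_s)+\eta_s)\,ds+dB_s+\sigma\,dW_s\,,\qquad X_t=x\,.
\end{equation}
The filtration is any one for which $(B,W)$ is a Brownian motion. As long as $X$ stays in $\Omega$, It\^o's formula gives
\begin{equation}\label{itou}
du_0(s,X_s)=\big(\ell(X_s,\eta_s)-L(\alpha_s)-f_0(X_s)\big)ds+d(\text{local martingale})\,.
\end{equation}
The next lemma quantifies the repulsion from the boundary.

\begin{lem}\label{kato}
If $\E\int_t^T|\eta|^2ds<\infty$, the solution of \eqref{sde} stays in $\Omega$ on $[t,T]$. Assume moreover that $\E[\int_\tau^T|\eta|^2ds\,|\,\F_\tau]\le R$ for all stopping times $\tau$. Then, for some $a>0$ and all $\kappa,p>0$,
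\[
\E\Big[\int_\tau^{(\tau+\kappa)\wedge T}k(s,X_s)\,ds\,\Big|\,\F_\tau\Big]\le C_R\,\kappa^a\,,\qquad\E\exp\Big(p\int_t^Tk(s,X_s)\,ds\Big)\le C_{R,p}\,,
\]
uniformly in $(t,x)$.
\end{lem}

\begin{proof}
Along with the invariance of $\Omega$, we prove that for $r\in(0,1)$
\begin{equation}\label{hardy}
\E\Big[\int_\tau^T\frac{ds}{(d(X_s)+r)^2}\,\Big|\,\F_\tau\Big]\le C\big(1+|\log r|+|\log d(X_\tau)|+R\big)\,.
\end{equation}

In case (S), let $\phi=-\log\varrho$. By \eqref{bS} and $q'>1$,
\[
\nu\Delta\phi+(b+\eta)\cdot D\phi\le C+C|\eta|^2-c\,d^{-2}\,.
\]
As $\phi$ is bounded below and infinite at $\partial\Omega$, both claims follow from It\^o's formula.

In case (Q) with $\eta=0$, $X$ has the law of $x+B+\sigma W$ conditioned to stay in $\Omega$ until $T$, by Doob's transform. For general $\eta$, invariance follows from Girsanov's theorem, after stopping when $\int|\eta|^2$ reaches a given level.

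The function $\psi$ is bounded below by a multiple of the first Dirichlet eigenfunction. The latter is at least a multiple of a power of $d$, by a Harnack chain in the Lipschitz domain $\Omega$. So $0\le u_0\le C(1+|\log d|)$, and \eqref{itou} gives
\[
\E\Big[\int_\tau^T|\alpha_s|^2ds\,\Big|\,\F_\tau\Big]\le C\big(1+|\log d(X_\tau)|+R\big)\,.
\]
Since $\Omega$ has uniform exterior balls, $\Delta d\le C$ in the sense of distributions. Hence $\phi=-\log(d+r)$ satisfies
\[
\Delta\phi\ge(d+r)^{-2}-C(d+r)^{-1}\,,\qquad|D\phi|\le(d+r)^{-1}\,,
\]
and its oscillation is at most $C+|\log r|$. It\^o's formula for mollifications of $\phi$, with Young's inequality, gives \eqref{hardy}.

Now apply \eqref{hardy} at the first time after $\tau$ at which $r/2\le d(X)\le r$. The expected time spent in this shell is then at most $Cr^2(1+|\log r|)$, whatever the starting point. Summing over the dyadic $r\le\sqrt\kappa$, the part of $\int d^{-\gamma}ds$ where $d\le\sqrt\kappa$ has conditional expectation $O(\kappa^{(2-\gamma)/4})$. The remaining part is $O(\kappa^{1-\gamma/2})$. This proves the first estimate. The second follows from Khasminskii's lemma on consecutive short intervals.
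\end{proof}

\begin{lem}\label{cost}
The control $\alpha=b+\eta$ is admissible if and only if $\E\int_t^T\ell(X_s,\eta_s)ds<\infty$. In that case
\[
\E\Big[\int_t^TL(\alpha_s)\,ds+u_0(T,X_T)\Big]=u_0(t,x)+\E\int_t^T\big(\ell(X_s,\eta_s)-f_0(X_s)\big)ds\,.
\]
\end{lem}

\begin{proof}
Let $\tau_j$ be the minimum of $T$ and the exit time from $\{d>1/j\}$. If $\E\int\ell<\infty$, then $X$ stays in $\Omega$, and \eqref{itou} with Fatou's lemma shows that $\alpha$ is admissible.

Let now $\alpha$ be admissible. By \eqref{itou}, it suffices to show that
\[
\E[u_0(\tau_j,X_{\tau_j});\tau_j<T]\to0\,.
\]
Set $u^\eps=-2\nu\log\frac{\psi+\eps}{1+\eps}$ in case (Q), and $u^\eps=c'(\varrho+\eps)^{-\beta}$ with $c'$ small in case (S). These functions are bounded, and $-\partial_tu^\eps-\nu\Delta u^\eps+H(Du^\eps)\le C$ uniformly in $\eps$. Thus $u^\eps(s,X_s)+\int_t^s(L(\alpha)+C)dr$ is a submartingale. As $\eps\downarrow0$, $1+u^\eps$ increases to a function comparable to $1+u_0$. Therefore
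\[
\E[u_0(\tau_j,X_{\tau_j});\tau_j<T]\le C\,\E\Big[1+u_0(T,X_T)+\int_t^T|L(\alpha_s)|ds\,;\ \tau_j<T\Big]\,,
\]
which tends to zero.
\end{proof}

From now on we write $F$ for $F-f_0$. By Lemma \ref{cost}, the constrained game is equivalent to the game with dynamics \eqref{sde}, running cost $\ell+F$ and terminal cost $G$. We call \emph{reference process} the solution of \eqref{sde} with $\eta=0$.

\smallskip
We next describe the population for each path of $W$. A \emph{field} is a bounded Borel function $\zeta(s,x,W)$ which depends only on the path of $W$ up to time $s$. For a fixed continuous path of $W$, the reference process $X^{t,x}$ is defined up to its exit time from $\Omega$. If it exits, we freeze it at a fixed point of $\Omega$ and set $\zeta=0$ afterwards. For a given initial law, this happens with positive probability only for a negligible set of paths.

Writing $\E^B$ for the expectation in $B$ alone, we define the measure $m\Pi^\zeta_{t,s}$ by
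\begin{gather*}
\int\phi\,d(m\Pi^\zeta_{t,s})=\int\E^B\big[\mathcal E_s\,\phi(X^{t,x}_s)\big]m(dx)\,,\\
\mathcal E_s=\exp\Big(-\int_t^s\zeta(r,X^{t,x}_r)\cdot dB_r-\frac12\int_t^s|\zeta(r,X^{t,x}_r)|^2dr\Big)\,.
\end{gather*}
This is the law given $W$ of the solution $X^\zeta$ of \eqref{sde} with feedback $\eta=-\zeta$ and initial law $m$. It is unchanged if $\zeta$ is modified on a null set of $x$. By Pinsker's inequality, for every path of $W$ and every $m\in\PO$,
\begin{equation}\label{pinsker}
\big\|m\Pi^\zeta_{t,s}-m\Pi^{\zeta'}_{t,s}\big\|^2\le\E\Big[\int_t^s|\zeta-\zeta'|^2(r,X^\zeta_r)\,dr\,\Big|\,W\Big]\le\int_t^s\norm{\zeta_r-\zeta_r'}_\infty^2dr\,.
\end{equation}
Differentiating $\mathcal E_s$ in directions $\xi_1,\dots,\xi_j$ multiplies it by a polynomial in the quantities $\int\xi_i\cdot(dB+\zeta\,dr)$ and $\int\xi_i\cdot\xi_l\,dr$. Their moments under $\mathcal E_s$ are controlled by the supremum norms of the $\xi_i$. Hence $(\zeta,m)\mapsto m\Pi^\zeta_{t,s}$ is smooth with values in total variation, uniformly in $s$ and in the path of $W$.

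We call a field \emph{regular} if $|D\zeta|\le Cd^{-3/2}$ and $\norm{\zeta}_{j,1}\le C_j$ for all $j$, uniformly in $(s,W)$. In the next lemma $\phi$ and $f$ are random functions which may depend on the whole path of $W$, and $\rn{\phi}_\X=(\E\norm\phi_\X^2)^{1/2}$.

\begin{lem}\label{smooth}
Let $\zeta$ be regular, let $X$ solve \eqref{sde} with $\eta=-\zeta(s,X_s)$, and set $P_{t,r}\phi(x)=\E\,\phi(X_r)$.
\begin{itemize}
\item[(i)] $\norm{P_{t,r}\phi}_{\Lip}\le C_0\rn\phi_{\Lip}$.
\item[(ii)] If $\zeta=0$, then $\norm{P_{t,r}\phi}_{\Lip}\le C(r-t)^{-1/2}\rn\phi_{L^\infty}$.
\item[(iii)] For $s\ge0$,
\[
\Big\|P_{t,r}\phi+\int_t^rP_{t,r'}f_{r'}\,dr'\Big\|_{s+\frac32,0}\le C_s\Big(\rn\phi_{\mathcal C_*^{s+3/2}}+\sup_{r',W}\big(\norm{f_{r'}}_\infty+\norm{f_{r'}}_{s,2}\big)\Big)\,.
\]
\end{itemize}
Estimates (i) and (ii) also hold on $\Omega^N$ for $N$ reference processes with independent $B^j$ and the same $W$. The constants do not depend on $N$, if $\Omega^N$ carries the Euclidean distance.
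\end{lem}

\begin{proof}
(i) The drift $b-\zeta$ satisfies \eqref{twopoint} with a larger constant in $k$. Two solutions with the same noises then satisfy $|X_r-X'_r|\le J|x-x'|$, where
\[
J=\exp\int_t^T\big(k(s,X_s)+k(s,X'_s)\big)ds\,.
\]
Lemma \ref{kato} gives $\E J^2\le C$, which proves (i). For $N$ particles we sum the squares of these inequalities.

(ii) Let $X$ be the reference process from $x$. Let $X'$ solve \eqref{sde} from $x'$ with $\eta_s=(X_s-X'_s)/(r-s)$, switched off when $\int|\eta|^2$ reaches $1$. Lemma \ref{kato} applies to $X'$. As long as $\eta$ is active, \eqref{twopoint} gives
\[
|X_s-X'_s|\le J|x-x'|\,\frac{r-s}{r-t}\,.
\]
Hence $\vartheta=\E[\int_t^r|\eta|^2ds\,|\,W]$ satisfies $\E\vartheta\le C|x-x'|^2/(r-t)$.

Given $W$, we have $X_r=X'_r$ outside an event of probability at most $\min(1,\vartheta)$. By Pinsker's inequality, the conditional law of $X'_r$ is within $\sqrt\vartheta$ of that of the reference process from $x'$. So the conditional laws of the reference processes from $x$ and $x'$ are within $3\sqrt\vartheta$ in total variation, and the Cauchy--Schwarz inequality gives (ii). For $N$ particles we couple each of them in this way and add the energies.

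(iii) Consider a bounded solution of $\partial_tg+\frac12\Delta g+\mathsf b\cdot Dg+\mathsf f=0$ in $(0,\kappa)\times B_{3/4}$, where $\kappa\le1$ and $\mathsf b,\mathsf f$ are bounded in $\mathcal C^s$ in space. The standard interior estimate states that, for some $p=p(s)$,
\[
\norm{g(0)}_{\mathcal C^{s+3/2}(B_{1/4})}\le C\kappa^{-p}\big(\norm g_\infty+\sup_t\norm{\mathsf f}_{\mathcal C^s}\big)\,.
\]
The factor $\kappa^{-p}$ can be dropped if $\norm{g(\kappa)}_{\mathcal C^{s+3/2}}$ is added on the right. Both forms follow from Duhamel's formula with cut-off functions, and need no regularity in time.

Fix the path of $W$, and let $g(t',x)$ be the expectation in $B$ alone of $\phi(X_r)+\int_{t'}^rf(r',X_{r'})dr'$, with $X_{t'}=x$. Fix $y$, write $d=d(y)$, and let
\[
\tau=\inf\{t'\ge t:\sigma|W_{t'}-W_t|\ge d/8\}\wedge(t+d^2)\,.
\]
For $t'\le\tau\wedge r$ and $|z|<3/4$, the point $y+dz+\sigma(W_{t'}-W_t)$ stays at distance comparable to $d$ from $\partial\Omega$. In the variables $((t'-t)/d^2,z)$, the function $g$ solves an equation of the above form, with $\mathsf b$ bounded in $\mathcal C^s$ by Lemma \ref{profile}.

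We use the first form of the estimate if $\tau\le r$, and the second otherwise. In both cases the constant is at most $C(d^2/(\tau-t))^p$. By Brownian scaling, all its moments are bounded independently of $y$. Taking the expectation in $W$ proves (iii).
\end{proof}

\section{Construction and Lipschitz continuity of $U$}

Let $V$ be a Borel function on $[t_0,T]\times\Omega\times\PO$ such that $V(t):\PO\to\Lip$ is smooth, with bounds uniform in $t$. By \eqref{pinsker}, for each $(t,m)$ and each path of $W$ the equation
\begin{equation}\label{flow}
m_s=m\Pi^\zeta_{t,s}\,,\qquad\zeta_s=h_z\big(\cdot,D_xV(s,\cdot,m_s)\big)
\end{equation}
is a contraction for an exponentially weighted norm in time. So it has a unique solution, which is smooth in $m$, uniformly in $(s,W)$. Almost surely, the flow restarted from $(s,m_s)$ is the same flow.

\begin{defn}
Such a function $V$ is a \emph{mild solution} on $[t_0,T]$ if, for all $(t,x,m)$,
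\begin{equation}\label{mild}
V(t,x,m)=\E\Big[G(X_T,m_T)+\int_t^T\Big(F(X_s,m_s)-h\big(X_s,D_xV(s,X_s,m_s)\big)\Big)ds\Big]\,,
\end{equation}
where $X$ is the reference process from $(t,x)$ and $(m_s)$ solves \eqref{flow}.
\end{defn}

By the Markov property, \eqref{mild} also holds with $(T,G)$ replaced by $(r,V(r))$, for any $r\ge t$. The next lemma shows that a mild solution is a value function.

\begin{lem}\label{verif}
Let $V$ be a mild solution, and let $X$ solve \eqref{sde} with $\E\int_t^T\ell\,ds<\infty$. Set $Z_s=D_xV(s,X_s,m_s)$. Then, for all stopping times $\tau\ge t$,
\[
V(\tau,X_\tau,m_\tau)=\E\Big[G(X_T,m_T)+\int_\tau^T\big(F(X_s,m_s)+\ell(X_s,\eta_s)-\mathcal R(X_s,\eta_s,Z_s)\big)ds\,\Big|\,\F_\tau\Big].
\]
\end{lem}

\begin{proof}
Let first $\eta=0$, and set $f=F-h(\cdot,D_xV)$ along the flow. The process
\[
Y_s=V(s,X_s,m_s)+\int_t^sf(r,X_r)\,dr
\]
is a bounded martingale in the filtration of $(B,W)$. We claim that $d\langle Y,B\rangle_s=Z_s\,ds$.

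Let $g$ be the pathwise function in the proof of Lemma \ref{smooth}(iii), with data $f$ and $G(\cdot,m_T)$. Then $V(s,x,m_s)=\E[g(s,x)|\F^W_s]$, and the estimate proved there allows us to differentiate this identity in $x$. For a fixed path of $W$, the It\^o--Krylov formula gives
\[
Y_T=g(t,x)+\int_t^TDg(s,X_s)\cdot dB_s\,.
\]
So, for every bounded adapted $\xi$,
\[
\E\Big[Y_T\int_t^T\xi_s\cdot dB_s\Big]=\E\int_t^T\xi_s\cdot Dg(s,X_s)\,ds=\E\int_t^T\xi_s\cdot Z_s\,ds\,,
\]
because the future increments of $W$ are independent of $\F_s$. This proves the claim.

For general $\eta$, stop when $\int|\eta|^2$ reaches a given level and apply Girsanov's theorem. Since $V$ and $Z$ are bounded, we can remove the stopping, and we find that
\[
V(s,X_s,m_s)+\int_t^s(f-\eta\cdot Z)\,dr
\]
is a martingale. This is the statement, by \eqref{gap}.
\end{proof}

\begin{prop}\label{apriori}
There is a constant $\Lambda$, independent of $t_0$, such that every mild solution on $[t_0,T]$ satisfies
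\[
\norm{V(t,\cdot,m)}_{\Lip}\le\Lambda\,,\qquad\norm{V(t,\cdot,m^1)-V(t,\cdot,m^2)}_{\Lip}\le\Lambda\norm{m^1-m^2}\,.
\]
\end{prop}

\begin{proof}
\emph{First step: the bound in $x$.} Lemma \ref{verif} with $\eta=0$ bounds $V$ from above. With the feedback $\eta=-\zeta$, for which $\mathcal R=0$, it bounds $V$ from below. For this feedback it then gives $\E[\int_\tau^T|\eta|^2ds|\F_\tau]\le C$.

In case (Q), let $(X,\eta)$ be this optimal pair from $x$. Let $X'$ solve \eqref{sde} from $x'$ with the same process $\eta$ and the same noises. Lemma \ref{kato} applies to both, so $\E\sup_s|X_s-X'_s|\le C|x-x'|$. As $\ell$ does not depend on $x$, Lemma \ref{verif} gives $V(t,x',m)-V(t,x,m)\le C|x-x'|$.

In case (S), let $M=1+\sup_{t,m}\norm{V(t,\cdot,m)}_\Lip$. We use \eqref{mild} on $[t,(t+\kappa)\wedge T]$, with Lemma \ref{smooth}(i), (ii) and $h\le C|z|^q$. This gives
\[
M\le C\kappa^{-1/2}+C\kappa^{1/2}M^q\qquad\text{for all }\kappa\le1\,.
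\]
The choice $\kappa=M^{-q}$ yields $M\le CM^{q/2}$. So $M$ is bounded, since $q<2$.

\emph{Second step: monotonicity.} Let $m^i_s$ and $\zeta^i$ solve \eqref{flow} from $(t,m^i)$. Set $v=V(t,\cdot,m^1)-V(t,\cdot,m^2)$ and $\mathcal D=\sup_s\norm{m^1_s-m^2_s}$. For a trajectory $X$ let
\[
\mathcal I(X)=G(X_T,m^1_T)-G(X_T,m^2_T)+\int_t^T\big(F(X_s,m^1_s)-F(X_s,m^2_s)\big)ds\,.
\]
Let $X^i$ follow the feedback $-\zeta^i$. We apply Lemma \ref{verif} to $X^i$ with both flows. By \eqref{gap}, for any initial laws,
\[
\E\,v(X^1_t)\ge\E\,\mathcal I(X^1)+c\,\E\int_t^T|\zeta^1-\zeta^2|^2(s,X^1_s)\,ds\,,\qquad\E\,v(X^2_t)\le\E\,\mathcal I(X^2)\,.
\]
Starting both processes from a point $x$, we obtain $\norm v_\infty\le C\,\E\mathcal D$.

Now let $X^i_t$ have law $m^i$. Then $\E\,\mathcal I(X^1)\ge\E\,\mathcal I(X^2)$ by monotonicity, so
\[
c\,\E\int_t^T|\zeta^1-\zeta^2|^2(s,X^1_s)\,ds\le\norm v_\infty\norm{m^1-m^2}\,.
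\]
By \eqref{pinsker},
\[
\E\mathcal D^2\le2\norm{m^1-m^2}^2+C\norm{m^1-m^2}\,\E\mathcal D\,.
\]
Hence $\E\mathcal D^2\le C\norm{m^1-m^2}^2$.

\emph{Third step: conclusion.} Let $\Theta(t)$ be the largest Lipschitz constant of the maps $V(s):\PO\to\Lip$ for $s\ge t$. It is finite by definition. Subtract the two formulas \eqref{mild}, and use Lemma \ref{smooth}(i), (ii) with the previous steps. We get
\[
\Theta(t)\le C+C\int_t^T(s-t)^{-1/2}\Theta(s)\,ds\,,
\]
and Gronwall's lemma bounds $\Theta$.
\end{proof}

\begin{prop}\label{exist}
There is a mild solution on $[0,T]$.
\end{prop}

\begin{proof}
Assume that $V$ is a mild solution on $[t_1,T]$, starting with $t_1=T$ and $V(T)=G$. We extend it by a time step $\kappa$ which depends only on $\Lambda$ and on the data.

Fix $t\in[t_1-\kappa,t_1]$. Let $\mathcal B$ be the Banach space of scalar fields on $[t,t_1]$ with finite norm $\sup_{s,W}\norm{v_s}_\Lip$. For $v\in\mathcal B$ and $m\in\PO$, let $m_s=m\Pi^\zeta_{t,s}$ with $\zeta=h_z(\cdot,Dv)$, and define
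\[
\mathcal T(v,m)_s(x)=\E\Big[V(t_1,X_{t_1},m_{t_1})+\int_s^{t_1}\big(F(X_r,m_r)-h(X_r,Dv_r(X_r))\big)dr\,\Big|\,\F^W_s\Big]\,.
\]
Here $X$ is the reference process from $(s,x)$. The conditional expectation is the integral over $B$ and the future increments of $W$, so it is defined for every past.

By Lemma \ref{smooth}(i), (ii) and the smoothness of $\Pi$, the map $\mathcal T$ is smooth on bounded sets. On the ball of radius $R=C_0\Lambda+1$, Proposition \ref{apriori} and \eqref{pinsker} give
\[
\norm{\mathcal T(v,m)}_{\mathcal B}\le C_0\Lambda+C_R\sqrt\kappa\,,\qquad\norm{\mathcal T(v,m)-\mathcal T(v',m)}_{\mathcal B}\le C_R\sqrt\kappa\,\norm{v-v'}_{\mathcal B}\,.
\]
For small $\kappa$ there is thus a unique fixed point $v$ in this ball. It is smooth in $m$, with bounds uniform in $t$. We set $V(t,\cdot,m)=v_t$. This function is Borel, as a limit of Picard iterates.

Fix a path of $W$ on $[t,s]$ along which the population does not exit from $\Omega$. As a function of the future increments, $v$ is then the fixed point associated with $(s,m_s)$. Hence $v_s=V(s,\cdot,m_s)$ almost surely, and $(m_s)$ solves \eqref{flow}. By the tower property, $V$ is a mild solution on $[t_1-\kappa,T]$. Proposition \ref{apriori} applies again with the same $\Lambda$, so we reach $t=0$ in finitely many steps.
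\end{proof}

\section{Differentiability of $U$ in space and with respect to the measure}

In this section $V$ is the mild solution just constructed. All the constants are uniform in $t$, in $m$ and in the variables which are not displayed. The following elementary lemma, which goes back to Bernstein, lets us treat one variable at a time.

\begin{lem}\label{interp}
Let $f$ be defined on a product of finitely many unit balls or intervals. Assume that, for every $j$, its derivatives of order $j$ in each factor separately are bounded by $C_j$. Then $f$ is $\mathcal C^\infty$, with bounds depending only on $(C_j)$. If also $|f|\le\vartheta$, each derivative of $f$ is $O(\vartheta^{1-\theta})$, for every $\theta>0$.
\end{lem}

\begin{proof}
For any $p$, a first derivative in one factor is approximated within $O(r^p)$ by a finite difference formula of step $r$. In any other factor, this approximation is $O(1/r)$ in $\mathcal C^j$. For large $p$, the differences between consecutive dyadic steps are then summable in $\mathcal C^{j-1}$, by interpolation. So the first derivatives of $f$ satisfy the same assumption as $f$, and we iterate. The last claim is the Landau--Kolmogorov inequality.
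\end{proof}

\begin{prop}\label{regx}
For every $s$ we have $\norm{V(t,\cdot,m)}_{s,0}\le C_s$. Moreover $|D^2_xV|\le Cd(x)^{-3/2}$, and the field $\zeta$ in \eqref{flow} is regular.
\end{prop}

\begin{proof}
We recall the composition estimate: if $\Phi$ is smooth and $|z|\le R$, then $\norm{\Phi(\cdot,z)}_{\mathcal C^s}\le C_R(1+\norm z_{\mathcal C^s})$. Suppose that $\norm{D_xV}_{s,1}\le C$, which is true for $s=0$. By Lemma \ref{profile} and the composition estimate, $h(\cdot,D_xV)$ and $h_z(\cdot,D_xV)$ are bounded for $\norm\cdot_{s,1}$. Lemma \ref{smooth}(iii), applied to \eqref{mild}, gives $\norm V_{s+3/2,0}\le C$. Hence $\norm{D_xV}_{s+1/2,1}\le C$, and the first claim follows by induction.

On $B(y,d(y)/4)$ the oscillation of $V$ is $O(d(y))$. Lemma \ref{interp}, in rescaled variables, gives $|D_x^2V|\le Cd^{-1-\theta}$ for every $\theta>0$. The properties of $\zeta$ follow.
\end{proof}

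So far the derivative $V'(t,m)$ is only bounded in total variation. We now show that it is bounded in much weaker norms.

\begin{prop}\label{regy}
Let $\X=\Lip$ or $\X=\mathcal C^j_*$, with $j\ge2$. For every measure $\mu$ of mass zero,
\[
\norm{V'(t,m)\mu}_\Lip\le C_\X\norm\mu_{\X'}\,.
\]
\end{prop}

\begin{proof}
Let $m_s$ and $\zeta$ solve \eqref{flow} from $(t,m)$, and set $\bar\mu_s=\mu\Pi^\zeta_{t,s}$. We first claim that
\begin{equation}\label{dual}
\E\norm{\bar\mu_s}^2_{\X'}\le C\norm\mu_{\X'}^2\,.
\end{equation}
For a random test function $\phi$ we have $\E\int\phi\,d\bar\mu_s=\int P_{t,s}\phi\,d\mu$. This is at most $C\norm\mu_{\X'}\rn\phi_\X$, by Lemma \ref{smooth}(i) or (iii). The norm of $\X'$ is a supremum over a countable family of test functions. So we can choose $\phi$ measurably, with $\norm\phi_\X\le\norm{\bar\mu_s}_{\X'}$ and $\int\phi\,d\bar\mu_s\ge\frac12\norm{\bar\mu_s}_{\X'}^2$. This gives \eqref{dual}.

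For $\eps\in(0,1)$ let $|\mu|_\eps=\norm\mu_{\X'}+\eps\norm\mu$. Since $\norm{\bar\mu_s}\le\norm\mu$, estimate \eqref{dual} also holds for $|\cdot|_\eps$, uniformly in $\eps$. Let $\Theta(t)$ be the best constant in
\[
\norm{V'(s,m)\mu}_\Lip\le\Theta(t)|\mu|_\eps\qquad\text{for all }s\ge t\,,\ m\,,\ \mu\,.
\]
It is at most $C/\eps$. We show that it is bounded independently of $\eps$.

Let $\mu_s$ be the derivative of $m_s$ with respect to $m$ in the direction $\mu$, and set $z_s=V'(s,m_s)\mu_s$. Differentiating \eqref{flow} and using \eqref{pinsker}, we get
\[
\mu_s=\bar\mu_s+\Gamma_s\,,\qquad\norm{\Gamma_s}^2\le C\int_t^s\norm{z_r}_\Lip^2dr\,.
\]
Moreover $\norm{z_s}_\Lip\le\Theta(s)|\bar\mu_s|_\eps+C\norm{\Gamma_s}$. By Gronwall's lemma,
\[
\E\norm{\Gamma_s}^2\le C|\mu|_\eps^2\int_t^T\Theta^2dr\,,\qquad\rn{z_s}_\Lip^2\le C|\mu|_\eps^2\Big(\Theta(s)^2+\int_t^T\Theta^2dr\Big)\,.
\]
Next we differentiate \eqref{mild}. With $P$ the operator of the reference process,
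\[
V'(t,m)\mu=P_{t,T}\big[G'(m_T)\mu_T\big]+\int_t^TP_{t,s}\big[F'(m_s)\mu_s-\zeta_s\cdot Dz_s\big]ds\,.
\]
By Hypothesis (iii), $F'$ and $G'$ are bounded for $\norm\cdot_{\X'}$, with values in $\Lip$. Lemma \ref{smooth}(i), (ii) therefore gives
\[
\Theta(t)\le C+C\int_t^T(s-t)^{-1/2}\Theta(s)\,ds+C\Big(\int_t^T\Theta^2ds\Big)^{1/2}.
\]
By H\"older's inequality $\Theta(t)^3\le C+C\int_t^T\Theta^3ds$. So $\Theta\le C$, and we let $\eps\to0$.
\end{proof}

\begin{cor}\label{allder}
$V$ satisfies condition (a) of Definition \ref{classical}, and it is Lipschitz continuous in $m$ for $\dw$.
\end{cor}

\begin{proof}
Set
\[
K(y)=V'(t,m)(\delta_y-m)\,,\qquad K_2(y,y')=V''(t,m)(\delta_y-m,\delta_{y'}-m)\,.
\]
We use Proposition \ref{regy} with $\X=\Lip$. It shows that $V$ is Lipschitz for $\dw$ and that $y\mapsto K(y)$ is Lipschitz with values in $\Lip$. It also gives $V'\mu=\int K\,d\mu$, by density of finitely supported measures. Since $V''$ is a uniform limit of difference quotients of $V'$, it is represented in the same way by $K_2$. Thus $K$ and $K_2$ are flat derivatives of $V$. Taking $\X=\mathcal C^j_*$ and finite differences of Dirac masses for $\mu$, we see that $K$ is bounded in every $\mathcal C^j_*$ as a function of $y$.

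Let $m_\eps=m+\eps(\delta_{y'}-m)$, with $\eps\in[0,1]$. We rescale each space variable by its distance from $\partial\Omega$, and apply Lemma \ref{interp} three times.
\begin{itemize}
\item Applied to $V(t,x,m_\eps)$, it shows that $K$ is smooth in $x$.
\item Applied to $K(t,x,m_\eps,y)$, whose derivative at $\eps=0$ is $K_2(y,y')-K(y')$, it shows that $K$ and $K_2$ are smooth in $(x,y)$.
\item Applied to $K_2$, which is symmetric, it shows that $K_2$ is smooth in $(x,y,y')$.
\end{itemize}
All the bounds are uniform in the rescaled variables.

The derivatives $D_mV$ and $D_xD_mV$ are bounded, by the Lipschitz estimate on $K$. For $y\in B(y_0,d(y_0)/4)$ we have $K(m_\eps,y)-K(m_\eps,y_0)=O(d(y_0))$. The last part of Lemma \ref{interp} then gives
\[
|D^2_yK|\le Cd(y)^{-1-\theta}\,,\qquad|K_2(y,y')-K_2(y_0,y')|\le Cd(y_0)^{1-\theta}\,.
\]
We apply it once more, to the latter difference, and obtain
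\[
|D_yD_{y'}K_2|\le Cd(y)^{-2\theta}d(y')^{-1}\,.
\]
With $\theta=1/4$ and Proposition \ref{regx}, this proves \eqref{bounds}.

Since $|b|\le Ck$, Lemma \ref{kato} shows that $\E|X_{t+\kappa}-x|+\E\,\dw(m_{t+\kappa},m)\to0$ uniformly as $\kappa\to0$. By \eqref{mild} on $[t,t+\kappa]$, $V$ is then uniformly continuous in time, hence jointly continuous. By the higher order bounds, each derivative in Definition \ref{classical}(a) is a locally uniform limit of difference quotients of continuous functions. So it is continuous too.
\end{proof}

\section{Solvability of the second order Master Equation}

If $\Phi(x,m)$ has the regularity in Definition \ref{classical}(a), then $\Phi^N=\Phi(x,\frac1N\sum_j\delta_{y_j})$ is of class $\mathcal C^2$ on $\Omega^{N+1}$. As in \cite{CDLL},
\begin{equation}\label{proj}
\begin{gathered}
D_{y_j}\Phi^N=\frac1ND_m\Phi(y_j)\,,\qquad D_xD_{y_j}\Phi^N=\frac1ND_xD_m\Phi(y_j)\,,\\
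D_{y_j}D_{y_l}\Phi^N=\frac1{N^2}D^2_{mm}\Phi(y_j,y_l)+\frac{\mathbf 1_{j=l}}ND_yD_m\Phi(y_j)\,.
\end{gathered}
\end{equation}
Given $V$, we define
\begin{align*}
\mathcal A_s\Phi={}&\nu\Delta_x\Phi+b(s,x)\cdot D_x\Phi+\int_\Omega\big(\nu\,\dv_yD_m\Phi+\sigma^2\dv_xD_m\Phi\big)\,dm\\
&+\int_\Omega\big(b(s,y)-h_z(y,D_xV(s,y,m))\big)\cdot D_m\Phi\,dm+\frac{\sigma^2}2\iint_{\Omega^2}\tr\, D^2_{mm}\Phi\,dm\,dm\,.
\end{align*}
By the definitions of $b$ and $h$, the function $U=u_0+V$ solves the equation in \eqref{Master} if and only if
\begin{equation}\label{reduced}
-\partial_tV-\mathcal A_tV+h(x,D_xV)=F(x,m)\,.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main1}, except uniqueness of $U$]
\emph{Existence.} Let $V$ be the mild solution. Fix $(t,x,m)$, with $m$ compactly supported in $\Omega$, and set $\Phi=V(t+\kappa,\cdot,\cdot)$. Let $X$ be the reference process. Let $Y^1,\dots,Y^N$ follow the feedback $-\zeta$, with independent private noises and independent initial positions of law $m$. Given $W$, they are independent with law $m_s$.

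We apply It\^o's formula to $\Phi^N(X,Y^1,\dots,Y^N)$ and use \eqref{proj}. The gradients are bounded. The drift terms are bounded by
\[
C\Big(d(X_s)^{-3/2}+\frac1N\sum_jd(Y^j_s)^{-3/2}\Big)\,,
\]
which is uniformly integrable in $(s,\omega)$ by Lemma \ref{kato}. The diagonal term $N^{-2}\sum_j\tr\,D^2_{mm}\Phi(Y^j,Y^j)$ tends to zero in $L^1$. By the conditional law of large numbers and Corollary \ref{allder}, we obtain in the limit
\[
\E\,\Phi(X_{t+\kappa},m_{t+\kappa})=\Phi(x,m)+\E\int_t^{t+\kappa}\mathcal A_s\Phi(X_s,m_s)\,ds\,.
\]
Together with \eqref{mild} on $[t,t+\kappa]$, this gives
\[
V(t,x,m)-V(t+\kappa,x,m)=\E\int_t^{t+\kappa}\big(\mathcal A_s\Phi+F-h(\cdot,D_xV(s))\big)(X_s,m_s)\,ds\,.
\]

Let $2r_0$ be the distance of $\{x\}\cup\mathrm{supp}\,m$ from $\partial\Omega$. The drifts are bounded on $\{d\ge r_0\}$, so a particle leaves this set before time $t+\kappa$ with probability $o(\kappa)$. By Lemma \ref{kato}, applied at the exit time, the region $\{d<r_0\}$ contributes $o(\kappa)$ to the integral. Elsewhere the integrands are bounded and continuous.

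Dividing by $\kappa$, we find that the right derivative of $V$ in $t$ exists and is given by \eqref{reduced}. It is continuous in $t$, so $V(\cdot,x,m)$ is of class $\mathcal C^1$.

If only $\int d^{-3/2}dm<\infty$, we approximate $m$ by its normalized restrictions to compact sets. We pass to the limit in the integrated form of \eqref{reduced}, using \eqref{bounds} and dominated convergence.

\emph{The equilibrium.} By Lemmas \ref{cost} and \ref{verif}, the feedback $b-\zeta=-H_p(D_xU)$ is optimal against the flow \eqref{flow}, and its value is $U$. So it is an equilibrium. Call $\eta$ the corresponding process in \eqref{sde}.

Let $(m'_s,X',\eta')$ be another equilibrium from $(t,m)$. Let $\mathcal J(\cdot\,;\cdot)$ denote the expected cost with running term $\ell+F$ and terminal term $G$. Lemma \ref{verif} and the optimality of $\eta'$ give
\[
\mathcal J(\eta';m_\cdot)-\mathcal J(\eta;m_\cdot)=\E\int_t^T\mathcal R\big(X'_s,\eta'_s,D_xV(s,X'_s,m_s)\big)ds\,,
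\]
\[
\mathcal J(\eta;m'_\cdot)-\mathcal J(\eta';m'_\cdot)\ge0\,.
\]
The sum of the two left-hand sides is nonpositive, by monotonicity. So $\eta'_s=-\zeta(s,X'_s)$ by \eqref{gap}, and $m'_s=m_s$.
\end{proof}

\section{The convergence problem and uniqueness}

We look for solutions of \eqref{Nash} of the form $v^i=u_0(t,x_i)+w^i$. Let $\mathcal L^N$ be the generator of $N$ reference processes with the same $W$, and let $P^N_{t,s}$ be their transition operator. Then \eqref{Nash} becomes
\begin{equation}\label{Nashred}
\begin{gathered}
-\partial_tw^i-\mathcal L^Nw^i+h(x_i,D_iw^i)+\sum_{j\ne i}h_z(x_j,D_jw^j)\cdot D_jw^i=F(x_i,m^i_{\boldsymbol x})\,,\\
w^i(T,\boldsymbol x)=G(x_i,m^i_{\boldsymbol x})\,.
\end{gathered}
\end{equation}

For $R>0$ let $h^R$ be the product of $h$ with a smooth compactly supported function of $z$, equal to $1$ for $|z|\le R+1$. With $h^R$ in place of $h$, the nonlinearity in \eqref{Nashred} is locally Lipschitz and has linear growth in the gradient. By Lemma \ref{smooth}(i), (ii), Picard iteration in Duhamel's formula gives a global solution $w^{R}$, Lipschitz in $\boldsymbol x$, for every $N$. It is classical by interior regularity.

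Conversely, a bounded classical solution of \eqref{Nashred} with bounded gradient satisfies Duhamel's formula, by It\^o's formula. Gronwall's lemma shows that there is at most one such solution.

\begin{prop}\label{compare}
Let $u_0+V$ be any classical solution of \eqref{Master}, and set $u^i(t,\boldsymbol x)=V(t,x_i,m^i_{\boldsymbol x})$. Let $R\ge\sup|D_xV|$ and $e^i=w^{R,i}-u^i$. Then, for all $N\ge2$,
\[
\sup|e^i|\le\frac{C_R}N\,,\qquad\E\int_t^T|D_ie^i(s,\boldsymbol X_s)|^2ds\le\frac{C_R}{N^2}\,.
\]
Here $\boldsymbol X$ starts from any $(t,\boldsymbol x)$, and $X^j$ has drift $b-h^R_z(X^j,D_jw^{R,j})$.
\end{prop}

\begin{proof}
By \eqref{bounds} and \eqref{proj}, for $j\ne i$,
\[
|D_ju^i|\le\frac CN\,,\qquad\big|D_xV(t,x_j,m^j_{\boldsymbol x})-D_xV(t,x_j,m^i_{\boldsymbol x})\big|\le\frac CN\,.
\]
We evaluate \eqref{reduced} at $(x_i,m^i_{\boldsymbol x})$ and use \eqref{proj}. We find that $u^i$ solves the truncated system, up to a remainder $r^i$. This remainder comes from the difference of gradients just estimated, and from the term
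\[
\frac1{2(N-1)^2}\sum_{j\ne i}\tr\,D^2_{mm}V(t,x_i,m^i_{\boldsymbol x},x_j,x_j)\,.
\]
Hence $|r^i|\le CN^{-2}\sum_jd(x_j)^{-3/2}$. The remainder is not bounded. However, Lemma \ref{kato} applies to each $X^j$ and gives
\[
\E\int_t^T|r^i(s,\boldsymbol X_s)|\,ds\le\frac CN\,,
\]
uniformly in the starting point.

Subtracting the two systems, we see that the drift of $e^i(s,\boldsymbol X_s)$ is bounded by
\[
C|D_ie^i|+\frac CN\sum_{j\ne i}|D_je^j|+|r^i|\,.
\]
Its quadratic variation is at least $\int|D_ie^i|^2ds$. Let
\[
\eps(s)=\max_i\sup_{\boldsymbol x}|e^i(s,\boldsymbol x)|\,,\qquad\bar\eps=\sup_s\eps(s)\,,\qquad A=\max_i\E\int_t^T|D_ie^i|^2ds\,.
\]
Since $e^i(T)=0$, It\^o's formula for $(e^i)^2$ and Young's inequality give
\[
e^i(t,\boldsymbol x)^2+\E\int_t^T|D_ie^i|^2ds\le\frac A2+C\int_t^T\eps(s)^2ds+\frac{C\bar\eps}N\,.
\]
Taking the maximum over $i$, we absorb $A/2$. Then both $A$ and $\eps(t)^2$ are bounded by $C\int_t^T\eps^2ds+C\bar\eps/N$. Gronwall's lemma gives $\bar\eps\le C/N$, and then $A\le C/N^2$.
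\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main1}]
Let $u_0+V$ and $u_0+\tilde V$ be two classical solutions, and let $R$ bound both gradients. By Proposition \ref{compare},
\[
|V-\tilde V|(t,x_i,m^i_{\boldsymbol x})\le\frac CN\qquad\text{for all }N\text{ and }\boldsymbol x\,.
\]
Every $m\in\PO$ is a limit of such empirical measures, so $V=\tilde V$ by continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We show that the truncation is inactive for large $N$. The function $V$ is Lipschitz in $x$, and Lipschitz in $m$ for $\dw$. So $\norm{u^i(t)}_\Lip\le\Lambda_1$ on $\Omega^N$, for some $\Lambda_1$ independent of $N$. We may assume $C_0\ge1$. Choose $R=2C_0\Lambda_1+1$, and write $w=w^R$.

Let $M$ be the supremum over $i$, $t$ and $\boldsymbol x$ of the Euclidean norm of the full gradient of $w^i$. The terms of the truncated system other than $\partial_tw^i+\mathcal L^Nw^i$ are bounded by $C_R(1+\sqrt NM)$.

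We write Duhamel's formula on $[t,t']$, with $t'=(t+\kappa)\wedge T$, and split $w^i(t')=u^i(t')+e^i(t')$. Recall that $e^i(T)=0$. Since the constants in Lemma \ref{smooth}(i), (ii) do not depend on $N$, Proposition \ref{compare} gives
\[
M\le C_0\Lambda_1+\frac{C_R}{N\sqrt\kappa}+C_R\sqrt\kappa\,\big(1+\sqrt NM\big)\,.
\]
We choose $\kappa=(4C_R^2N)^{-1}$ and obtain
\[
M\le2C_0\Lambda_1+\frac C{\sqrt N}\,.
\]
This is at most $R$ for $N\ge N_0$. So $w$ solves \eqref{Nashred}, and we have already seen that it is unique. The two estimates of the theorem follow from Proposition \ref{compare}, because $H_p$ is Lipschitz.

Finally, suppose that player $i$ uses an admissible control $b+\eta$, while the others keep their feedbacks. By Lemma \ref{cost} and It\^o's formula for $w^i$, the cost of player $i$ is
\[
v^i(t,\boldsymbol x)+\E\int_t^T\mathcal R\big(X^i_s,\eta_s,D_iw^i(s,\boldsymbol X_s)\big)ds\,.
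\]
By \eqref{gap}, it is minimal for the feedback $b-h_z(x_i,D_iw^i)=-H_p(D_iv^i)$. Hence these feedbacks form a Nash equilibrium.
\end{proof}

\end{document}
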